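\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{fact}[tm]{Fact}
\theoremstyle{remark}
\newtheorem{rmk}[tm]{Remark}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Aa}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\ov}{\overline}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title[A Betti picture in positive characteristic]{A Betti picture for Non Abelian Hodge Theory\\ in positive characteristic}
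\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of arbitrary dimension in characteristic $p$, with a lift to the Witt vectors, and let $r<p/4$. The inverse Cartier transform, followed by the degeneration of connections to Higgs fields, defines an endomorphism $\Psi$ of the $\ell$-adic cohomology of the moduli space of rank $r$ Higgs bundles on $X$. We prove that the Lefschetz number of $\Psi^n$ is the number of semisimple representations into $GL_r(\mathbb F_{p^n})$ of the fundamental group of the geometric generic fiber. Thus the Dolbeault and de Rham moduli spaces of $X$ compute the zeta function of the character variety. No hypothesis is made on the ramification of the representations, or on the singularities of the moduli spaces. As a consequence, the number of homomorphisms from this fundamental group to $GL_r(\mathbb F_{p^n})$ does not depend on the lift.
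\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth complex projective variety carries three moduli spaces of objects of rank $r$: the Dolbeault space $M_{Dol}$ of semistable Higgs bundles with vanishing Chern classes, the de Rham space $M_{dR}$ of flat connections, and the Betti space, or character variety, of semisimple representations of the fundamental group. The Non Abelian Hodge Theorem \cite{Si94} makes them homeomorphic.

In characteristic $p>0$, the first two spaces still exist and are closely related. Ogus and Vologodsky \cite{OV} match nilpotent Higgs fields with connections of nilpotent $p$-curvature. For curves, \cite{Gr,CZ} remove the nilpotence condition, locally over the Hitchin base. For curves and coprime rank and degree, de Cataldo and Zhang \cite{dCZ} prove that the two spaces have the same cohomology. They deduce a $p$-multiplicative periodicity, which identifies the cohomology of the Dolbeault spaces of degrees $d$ and $pd$.

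As is observed at the start of \cite{dCZ}, this theory lacks a Betti side. The fundamental group of the variety in characteristic $p$ is too small: its mod $p$ representations account only for bundles with zero Higgs field \cite{LS}. If the variety lifts to the Witt vectors, then the Higgs--de Rham flow of \cite{LSZ19} produces mod $p$ local systems on the generic fiber, but only crystalline ones.

In this paper we supply a Betti side, in every dimension. It is the whole mod $p$ character variety of the generic fiber, and the operator behind the $p$-multiplicative periodicity turns out to count its points.

Let $k$ be algebraically closed of characteristic $p$. Let $\cX$ be smooth and projective over $W=W(k)$, with connected special fiber $X$, and let $\Pi$ be the \'etale fundamental group of its geometric generic fiber. Assume that $4r<p$. The spaces $M_{Dol}$ and $M_{dR}$ of $X$ are fibers of the space $M_{Hod}$ of $\lambda$-connections. The inverse Cartier transform $c$ maps the nilpotent cone $N\subseteq M_{Dol}$ to $M_{dR}$. We obtain a ring endomorphism in $\ell$-adic cohomology
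\begin{equation}\label{psi}
\Psi:\ H^*(M_{Dol})\simeq H^*(M_{Hod})\longrightarrow H^*(M_{dR})\xrightarrow{\ c^*\ }H^*(N)\simeq H^*(M_{Dol}).
\end{equation}
Going around the same circle of maps from the third term, we obtain an endomorphism $\Psi$ of $H^*(M_{dR})$. We write $\Tr$ for the alternating sum of traces. Our main results are the following.

\head{Theorem \ref{main} (Betti--Dolbeault trace formula).} For every $q=p^n$,
\[
\#\left\{\begin{array}{c}\text{semisimple }\Pi\to GL_r(\Fq),\\ \text{up to conjugation}\end{array}\right\}
=\Tr\big(\Psi^n\,|\,H^*(M_{Dol})\big)=\Tr\big(\Psi^n\,|\,H^*(M_{dR})\big).
\]
The left side is the number of $\Fq$-points of the character variety. The representations counted may be wildly ramified along $X$. Every complex projective manifold has a model $\cX$ for all but finitely many $p$, so the formula applies to its character variety at all those primes larger than $4r$.

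\head{Theorem \ref{irr} (Irreducible representations and stable Higgs bundles).} The number of absolutely irreducible representations is the Lefschetz number of $\Psi^n$ on the compactly supported cohomology of the stable part of $N$.

\head{Theorem \ref{indep} (Same variety, different lifts).} The zeta function of the mod $p$ character variety of $\Pi$, and the numbers $\#\operatorname{Hom}(\Pi,GL_r(\Fq))$, depend only on $X$. Grothendieck's specialization theorem gives such a statement for finite groups of order prime to $p$. It does not apply here as soon as $r\ge2$.

\head{The method.} We rigidify Higgs bundles by generating vectors at a base point. The rigidified nilpotent cone is a projective scheme $F$. Let $O$ be the valuation ring of the completed algebraic closure of $k(\!(t)\!)$. In \S\ref{flow} we construct a contracting self-map $\Phi$ of $F(O/t)$: apply $c$, multiply the connection by $t$, and take a semistable reduction. Frobenius multiplies the $t$-adic precision by $p$, and the main estimate is that semistable reduction loses at most $2r-2$. In \S\ref{periodic} we identify the fixed points of $\Phi^n$ with all the rigidified $\Fq$-representations of $\Pi$, by means of prismatic crystals. In \S\ref{trace} we prove a Lefschetz formula for maps that are defined only modulo $t$, and we show that $\Phi$ induces $\Psi$ in cohomology.

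\head{Earlier work.} The composition \eqref{psi} is modeled on the proof of the periodicity theorem of \cite{dCZ}. For curves and coprime degree, its effect on tautological classes is computed in \cite{dCMSZ}, the points of the character variety are counted in \cite{HRV}, and the $P=W$ theorem \cite{MS,HMMS} ties that count to the cohomology of $M_{Dol}$. Theorem \ref{main} is in the same spirit, but it uses none of these results.

The map $\Phi$ is a form over $O/t$ of the Higgs--de Rham flow \cite{LSZ19,SYZ}. Its construction adapts arguments of Langton \cite{Lt} and Simpson \cite{Si10}. The passage from approximate to exact Frobenius modules is a standard device in $p$-adic Hodge theory, and our tools there are those of \cite{BS22,BS23,BL,Ti}; see \cite{Bh} for an account of the non abelian theory. The idea of counting local systems by a Lefschetz formula on a moduli space is Deligne's \cite{De}; see \cite{Yu,Iso} for results in that direction. Those works count a different set, namely the Frobenius invariant $\ell$-adic local systems, or isocrystals, on a variety over a finite field. That contracting fixed points have local term one is familiar from \cite{Fu}.

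We prove an identity of traces, and we do not claim an isomorphism with the cohomology of the character variety. We have not tried to optimize the bound $4r<p$.

\subsection{Notation and preliminaries}\label{notation}

\head{The standing assumptions.} We keep $k,W,\cX,X$ as above, with $\dim X\geq 1$. We fix an ample line bundle on $X$, a point $x\in\cX(W)$, and integers $r,m,n\ge1$ with $4r<p$. We set
\[
q=p^n,\qquad w=r-1,\qquad a=4r/p<1 .
\]
Let $C$ be the completed algebraic closure of $W[1/p]$, so that $\Pi=\pi_1(\cX_C,x)$. This group is topologically finitely generated. Its representations are understood to be continuous.

\head{Cohomology.} We use \'etale cohomology with coefficients in $\Lambda=\mathbb Z/\ell^j$ or $\mathbb Q_\ell$, where $\ell\ne p$. The symbol $\Tr$ refers to $\mathbb Q_\ell$. We trivialize Tate twists, and we do not distinguish between universally homeomorphic schemes when taking cohomology.

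\head{The valued field.} Let $K$ be the completed algebraic closure of $k(\!(t)\!)$, with valuation ring $O$. We identify $K$ with the tilt of $C$, by $t=p^\flat$. The valuation of $t$ is $1$, and $t^b$ denotes an element of valuation $b\in\mathbb Q$. The letter $\oo=k[\![\pi]\!]\subset O$ denotes the valuation ring of a finite extension of $k(\!(t)\!)$, which we enlarge when convenient. The ring $O/t^b$ is the union of the rings $\oo/t^b$. A bar denotes reduction modulo $\pi$.

\head{Semistability.} Higgs fields and $\lambda$-connections are integrable. We call a $\lambda$-connection on $X$ \emph{(semi)stable} if it is torsion free, slope (semi)stable, \emph{and has vanishing $\ell$-adic Chern classes}. The following is due to Langer \cite[Thms.~2.1, 2.2]{La22}. It requires only that $X$ lift modulo $p^2$.

\begin{fact}\label{langer}
A semistable Higgs sheaf or connection of rank at most $p$ is locally free. Its saturated invariant subsheaves of degree zero, and the corresponding quotients, are locally free with vanishing Chern classes.
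\end{fact}

\subsection{Reminder on the inverse Cartier transform}\label{cartier}

Cover the $p$-adic completion of $\cX$ by finitely many affine charts $\operatorname{Spf}\widehat R_i$, each with \'etale coordinates and a lift $\sigma_i$ of Frobenius. Put $R_i=\widehat R_i/p$. We arrange that the chart $i=0$ contains $x$, that its coordinates vanish at $x$, and that $\sigma_0$ raises them to the $p$-th power. Fibers at $x$ are always computed in this chart. Let $\Fr$ denote absolute Frobenius, and set
\[
\zeta_i=d\sigma_i/p:\Fr^*\Omega^1_X\to\Omega^1_X,\qquad h_{ij}=(\sigma_j-\sigma_i)/p:\Fr^*\Omega^1_X\to\cO_X .
\]

A Higgs field has \emph{level $<p$} if every product of $p$ of its components vanishes. Let $S$ be a $k$-scheme, and let $(E,\theta)$ be a Higgs sheaf of level $<p$ on $X\times S$. The connection $c(E)$ on $X\times S$ is obtained by gluing copies of $\Fr^*E$, with connections and transition maps
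\begin{equation}\label{cformula}
\nabla_i=\nabla^{can}-\zeta_i(\Fr^*\theta),\qquad \exp\big(-h_{ij}(\Fr^*\theta)\big).
\end{equation}
This is the inverse Cartier transform of \cite{OV}, in the form of \cite{LSZ15}, applied to the Frobenius twist of $E$. We use three properties.
\begin{enumerate}
\item We have $c(E)(x)=\Fr_S^*E(x)$, so that $v\in E(x)$ gives a vector $\Fr^*v\in c(E)(x)$.
\item If $E$ is given over $\oo/t^b$, then $c(E)$ is defined over $\oo/t^{pb}$.
\item Over an algebraically closed field, $c$ is a bijection from the Higgs subsheaves of $E$ to the horizontal subsheaves of $c(E)$, and it acts as $\Fr^*$ in $K$-theory \cite[Thm.~2.8]{OV}. Hence it preserves semistability and stability.
\end{enumerate}

\subsection{The moduli spaces and the operator $\Psi$}\label{moduli}

\head{The Hodge moduli space.} Let $M_{Hod}\to\Aa^1$ be the coarse moduli space of semistable $\lambda$-connections of rank $r$ on $X$. Its fibers at $0$ and $1$ are $M_{Dol}$ and $M_{dR}$. By Fact \ref{langer}, slope and Gieseker (semi)stability agree here. By \cite{La21}, $M_{Hod}$ is a quasi-projective GIT quotient, and the characteristic polynomial of the $p$-curvature defines a \emph{proper} Hodge--Hitchin morphism
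\[
h:M_{Hod}\longrightarrow A\times\Aa^1 .
\]
It is $\Gm$-equivariant, and its target is an affine space with positive weights. The fiber over the origin is the nilpotent cone $N$. We write $N^s$ for its stable locus.

\head{Framings.} Let $E$ be semistable. A tuple $v\in E(x)^m$ \emph{generates} $E$ if it is not contained in the fiber of a proper semistable subbundle. Such a pair $(E,v)$ has no non trivial automorphisms.

\begin{lm}[{\bf The framed moduli space}]\label{framed}
Semistable $\lambda$-connections of rank $r$ with a generating $m$-tuple have a fine moduli space $F_{Hod}$, which is projective over $M_{Hod}$.
\end{lm}

\begin{proof}
We follow King's argument \cite{Ki}. Write $M_{Hod}$ as the good quotient of a parameter scheme $Q$ by a general linear group. Let $Q'\to Q$ be the vector bundle of tuples $v$. It is affine over $M_{Hod}$. It has the same invariant functions as $Q$, because scalars act on $v$ with weight one. Linearize the action by $\det E(x)^{\pm1}$.

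A one-parameter subgroup with a limit at $(E,v)$ amounts to a decreasing $\mathbb Z$-filtration of $E$ by semistable subbundles such that $v$ lies in $E^{\ge0}(x)$. For the appropriate sign, its Mumford weight is $\sum_i i\operatorname{rk}\operatorname{gr}^iE$. If $v$ generates, then $E^{\geq0}=E$ and the weight is non negative. If not, there is a filtration in degrees $0,-1$ of negative weight. So the GIT-semistable points are the generating pairs. Their stabilizers are trivial, and the GIT quotient represents the moduli functor.
\end{proof}

Let $F\subseteq F_{Hod}$ be the closed subscheme where $\lambda=0$ and the Higgs field has level $<p$. Its support is the fiber of $F_{Hod}$ over the origin of $A\times\Aa^1$, so $F$ is projective. By \S\ref{cartier}, $(E,v)\mapsto(c(E),\Fr^*v)$ is a morphism $c:F\to F_{Hod}$. Likewise we have $c:N\to M_{Hod}$, up to a universal homeomorphism of the source. We denote by $F^{ns}\subseteq F$ and $F^{ns}_{Hod}\subseteq F_{Hod}$ the closed subsets where $E$ is not stable.

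\head{The operator $\Psi$.} Let $\cY$ be a $\Gm$-scheme that is proper and equivariant over an affine space with positive weights. Let $i:\cY_0\to\cY$ be the fiber over the origin. Then $i^*$ is an isomorphism in cohomology, by proper base change and the contraction lemma \cite[Lemma~4.2]{dCMM}. Given a map $c:\cY_0\to\cY$, we set
\[
\Psi=c^*\circ(i^*)^{-1}:\ H^*(\cY_0)\longrightarrow H^*(\cY_0).
\]
Suppose that $\cY'\subseteq\cY$ is closed and $\Gm$-stable, and that $c(\cY_0')\subseteq\cY'$. Then the same formula, in relative cohomology, defines $\Psi$ on $H^*_c(\cY_0\setminus\cY_0')$. These operators commute with cup products, with long exact sequences, and with pull-backs by maps compatible with $c$. We apply this to $F_{Hod}$ and to $M_{Hod}$. In the second case we recover \eqref{psi}.

\begin{lm}[{\bf $\Psi$ is intrinsic}]\label{intrinsic}
The operators $\Psi$ on $H^*(F)$ and $H^*(N)$ do not depend on the lift $\cX$, nor on the $\sigma_i$.
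\end{lm}

\begin{proof}
Formula \eqref{cformula} defines a connection whenever $h$ is a cocycle and, for every $1$-form $\omega$, the form $\zeta_i(\Fr^*\omega)$ is closed and $(\zeta_j-\zeta_i)(\Fr^*\omega)=d(h_{ij}(\Fr^*\omega))$. These conditions are linear. So two choices of $(\zeta,h)$ on a common cover of $X$ are joined by a line. Semistability and generation are open conditions, and $F$ and $N$ are proper. Hence the two maps $c$ belong to a family parametrized by an open subset of this line. This subset is connected, so the two maps agree in cohomology.
\end{proof}

\section{A contracting self-map of the framed nilpotent cone}\label{flow}

The purpose of this section is to construct the map $\Phi:F(O/t^a)\to F(O/t)$.

\subsection{Good objects}\label{good}

We work in three abelian categories. The first two consist of the coherent sheaves on the $\pi$-adic completion of $X\otimes\oo$ endowed with a connection, or with a $t$-connection. The third is the category of crystals of \S\ref{prism}. In each case an object is given on the $i$-th chart by a finite $R_i[\![\pi]\!]$-module. An object killed by a power of $\pi$ has a class in $K_0(X)$, hence a degree and a Hilbert polynomial. A subobject is \emph{saturated} if the quotient has no $R_i$-torsion.

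We call an object \emph{good} if it is a finite successive extension of objects that are killed by $\pi$ and are stable connections, or stable Higgs bundles, of rank at most $r$. Good objects are locally free over the $R_i$. By Fact \ref{langer}, semistable objects of rank at most $r$ are good.

\begin{lm}\label{goodlemma}
Let $G$ be good.
\begin{enumerate}
\item Subobjects of $G$ have degree at most zero. If $S\subseteq G$ is saturated of degree zero, then $S$ and $G/S$ are good.
\item A quotient of $G$ whose class has vanishing Chern classes is good.
\item Kernels, images and cokernels of morphisms of good objects are good. The functor $G\mapsto G(x)$ is exact and faithful on good objects.
\end{enumerate}
\end{lm}

\begin{proof}
(1) The inequality is clear. For the rest we use induction on the length of $G$. Let $G_1\subseteq G$ be the first stable piece. The subobject $S\cap G_1$ is saturated of degree zero, so it is $G_1$ or $0$. In the first case, pass to $G/G_1$. In the second, $S$ embeds in $G/G_1$, where it agrees with its saturation in codimension one. As $S$ is reflexive, it equals that saturation, and the induction applies.

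(2) The kernel has degree zero, so its saturation is good. The kernel and its saturation have the same Hilbert polynomial, so they coincide.

(3) The image has degree zero, being both a quotient and a subobject of a good object. So the kernel is saturated of degree zero, and the image is good. The image is then reflexive, hence saturated as in (1). The last assertion follows from local freeness.
\end{proof}

We say that $v\in G(x)^m$ \emph{generates} $G$ if no non zero good quotient of $G$ kills $v$. By (3), this can be tested on $\ov G$, and a morphism from $G$ to a good object is determined by its value on a generating tuple.

\subsection{Semistable reduction with bounded loss of precision}

Let $(H,\nabla)$ be a bundle of rank $r$ with connection on $X\otimes\oo/t^{4r}$, such that $\ov H$ is semistable.

\head{Lattices.} Locally, lift $H$ to a projective $R_i[\![\pi]\!]$-module. If $t^{b+4r}H\subseteq L'\subseteq L\subseteq t^bH$, then $L/L'$ is a subquotient of the given sheaf $H/t^{4r}$, and it makes sense globally. We speak of lattices in $H[1/t]$, and of their quotients, with this understanding. All the quotients below fit in such a range. A \emph{$\nabla$-lattice} is a lattice stable under $\nabla$. A \emph{$t\nabla$-lattice} is one stable under $t\nabla$; its reduction modulo $t$ is a Higgs sheaf. A lattice $L$ of either kind is \emph{semistable} if $\ov L$ is. It is then locally free. The preimage in $L$ of a semistable subbundle of $\ov L$ is again a semistable lattice.

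\begin{pr}[{\bf Bounded semistable reduction}]\label{langton}
Let $v\in H(x)^m$ generate $\ov H$. There is a unique semistable $t\nabla$-lattice $M$ such that
\[
t^wH\subseteq M\subseteq t^{-w}H,\qquad v\in M(x)^m,\qquad v\text{ generates }\ov M .
\]
\end{pr}

\begin{proof}
We start with the relative position of a $t\nabla$-lattice $M$ and a $\nabla$-lattice $H'$. At the generic point of $X$, choose a basis $e_i$ of $H'$ such that the $t^{a_i}e_i$ form a basis of $M$, with $a_1\le\dots\le a_r$. Call $a_r-a_1$ the \emph{spread}, and the differences $a_{j+1}-a_j$ the \emph{gaps}. Let $\ov{H'}_{\le b}$ be the image of $t^{-b}M\cap H'$ in $\ov{H'}$, and let $\ov M_{>b}$ be the image of $M\cap\pi t^bH'$ in $\ov M$. These two filtrations have the same graded pieces
\[
(M\cap t^bH')\big/(\pi M\cap t^bH'+M\cap\pi t^bH').
\]
Therefore
\begin{equation}\label{zass}
[\ov M]=[\ov{H'}]\ \text{ in }K_0(X),\qquad \deg(\ov M/\ov M_{>b})=\deg\ov{H'}_{\le b}.
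\end{equation}
Write $\nabla e_l=\sum_i\omega_{il}e_i$. Since $t\nabla$ preserves $M$, the form $\omega_{il}$ has valuation at least $a_i-a_l-1$. Hence
\begin{equation}\label{gap}
\text{if $a_{j+1}-a_j>1$, then the saturation of $\ov{H'}_{\le a_j}$ is horizontal.}
\end{equation}

\head{CLAIM 1:} \emph{There is a semistable $t\nabla$-lattice $M_0$ with $t^wH\subseteq M_0\subseteq H$.}
Consider the $t\nabla$-lattices $t^rH\subseteq M\subseteq H$ for which $\deg(M/t^rH)$ is maximal. Choose one with minimal spread relative to $H$. After saturating $M/t^rH$, we may assume that $M$ is reflexive.

Suppose that $a_{j+1}-a_j>1$, and let $M'$ be the preimage of $\ov M_{>a_j}$. It is a $t\nabla$-lattice containing $t^rH$, with smaller spread. By \eqref{zass} and \eqref{gap}, $\deg(M/M')\le0$. This contradicts the choice of $M$. So all gaps are at most $1$, and $M_0=t^{-a_1}M$ lies between $t^wH$ and $H$.

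The degree of $M_0/t^rH$ is still maximal, since $\deg\ov M=0$. As $\pi M_0\supseteq t^rH$, maximality shows that $\ov M_0$ has no Higgs quotient of negative degree. It is torsion free, and its Chern classes vanish by \eqref{zass}. CLAIM 1 follows.

\head{CLAIM 2:} \emph{If $M$ is a semistable $t\nabla$-lattice between $t^rH$ and $t^{-w}H$, then there is a semistable $\nabla$-lattice $H'$ with $M\subseteq H'\subseteq t^{-w}M$.}
Start with $H'=H$, and suppose that $a_{j+1}-a_j>1$. By \eqref{zass} and the semistability of $\ov M$, the sheaf $\ov{H'}_{\le a_j}$ has degree at least zero. By \eqref{gap} and Fact \ref{langer}, its saturation is a semistable subbundle. Replace $H'$ by the preimage of this subbundle. The gap decreases, and the other gaps do not change. We repeat until all gaps are at most $1$, and then we rescale $H'$.

\head{CLAIM 3:} \emph{Let $L,L'$ be semistable lattices of the same kind whose fibers contain $v$. If $v$ generates $\ov L$, then $L\subseteq L'$.}
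Choose $b\geq 0$ minimal with $t^bL\subseteq L'$. The morphism of good objects $L/t^bL\to t^{-b}L'/L'$ kills $v$, so it is zero.

\smallskip
CLAIM 3 gives uniqueness. For existence, consider the semistable $t\nabla$-lattices between $t^wH$ and $t^{-w}H$ whose fiber contains $v$. The lattice $t^{-w}M_0$ is one. Let $M$ be a minimal one. If $v$ lies in a proper semistable subbundle of $\ov M$, let $M'\subsetneq M$ be its preimage. CLAIM 2 gives $M'\subseteq H'\subseteq t^{-w}M'$, and CLAIM 3 gives $H\subseteq H'$. Thus $t^wH\subseteq M'$, against the minimality of $M$.
\end{proof}

\subsection{The map $\Phi$}\label{Phi}

Let $(E,v)\in F(\oo/t^a)$. As $pa=4r$, the connection $H=c(E)$ is defined over $\oo/t^{4r}$. Apply Proposition \ref{langton} to $(H,\Fr^*v)$, and set
\[
\Phi(E,v)=(M/tM,\ \Fr^*v),\qquad\text{with Higgs field }t\nabla .
\]
A product of $2w+1$ components of $t\nabla$ maps $M$ into $t^{w+1}H\subseteq tM$. So this Higgs field has level $<p$. By uniqueness, the construction commutes with extensions of $\oo$. We have defined
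\begin{equation}\label{Phimap}
\Phi:F(O/t^a)\longrightarrow F(O/t).
\end{equation}
As $a<1$, we may also regard $\Phi$ as a self-map of $F(O/t)$.

Let $F'$ be the scheme of triples $(E,v,E\to E'')$, where $(E,v)\in F$ and $E''$ is a Higgs quotient bundle with vanishing Chern classes and $0<\operatorname{rk}E''<r$. By Lemma \ref{goodlemma}(2) it is closed in a relative Quot scheme, so it is projective. Its image in $F$ is $F^{ns}$.

\begin{lm}[{\bf $\Phi$ preserves reducibility}]\label{red}
If $y\in F(O/t^a)$ lifts to $F'(O/t^a)$, then $\Phi(y)$ lifts to $F'(O/t)$.
\end{lm}

\begin{proof}
The bundle $H''=c(E'')$ is a quotient of $H$. Let $M''$ be the image of $M$; it is a lattice between $t^wH''$ and $t^{-w}H''$. By \eqref{zass}, the Chern classes of $\ov{M''}$ vanish. By Lemma \ref{goodlemma}(2), $\ov{M''}$ is good. So $M''/t$ is a locally free quotient of $M/t$.
\end{proof}

\section{Periodic points and representations of the fundamental group}\label{periodic}

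In this section we prove Theorem \ref{fix}, which identifies the fixed points of $\Phi^n$.

\subsection{Reminder on prismatic crystals modulo $p$}\label{prism}

\head{Crystals.} Consider the prism $\mathfrak S=(W[\![t]\!],(t-p))$, with $\varphi(t)=t^p$. The rings $B_i=\widehat R_i[\![t]\!]$, with the Frobenius lifts $\sigma_i$, are prisms that cover the final object of the prismatic site of $\cX$ over $\mathfrak S$. Let $B_{ij}$ and $B_{ijk}$ be their products in this site. These are prismatic envelopes, flat over each factor \cite[Prop.~3.13]{BS22}. Set
\[
A_\bullet=(B_\bullet/p)\otimes_{k[\![t]\!]}\oo,\qquad\text{so that }A_i=R_i[\![\pi]\!].
\]
A \emph{crystal} is a collection of finite $A_i$-modules, with isomorphisms $\varepsilon_{ij}$ over $A_{ij}$ that satisfy the cocycle condition over $A_{ijk}$. By flatness, crystals form an abelian category. Sections supported on a closed subset of $X$ form a subcrystal, so saturations of subcrystals are subcrystals.

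A \emph{Laurent crystal} is defined in the same way, with finite projective $A_i[1/t]$-modules. A \emph{lattice} in it is a crystal contained in it that spans it. We write $\varphi^*$ for pull-back by the absolute Frobenius of $A_\bullet$.

\begin{fact}[{\bf \'Etale realization}]\label{etale}
In the colimit over $\oo$, Laurent crystals $\cV$ with an isomorphism $\varphi^{n*}\cV\simeq\cV$ are equivalent, as an exact category, to finite dimensional $\Fq$-representations $V$ of $\Pi$. For $\oo$ large, $V$ is the space of Frobenius invariants of $\cV(x)$, and $\cV(x)=V\otimes_{\Fq}\oo[1/t]$.
\end{fact}

This is the mod $p$ form, over $C$, of \cite[Cor.~3.8]{BS23}. We recall the argument. Over any $\Fq$-algebra, finite projective modules with an isomorphism $\varphi^{n*}\cV\simeq\cV$ are the same as \'etale $\Fq$-local systems \cite[Prop.~4.1.1]{Ka}, \cite[\S3]{BS23}. The perfection of $B_\bullet\widehat\otimes_{\mathfrak S}A_{\inf}$ corresponds to a perfectoid ring. Call its generic fiber $S_\bullet$. The tilt of $S_\bullet$ is the completed perfection of $\varinjlim_\oo A_\bullet[1/t]$. Tilting, completion of a henselian ring, and perfection preserve finite \'etale covers. Finally, $\operatorname{Spa}S_\bullet$ is the \v Cech nerve of a $v$-cover of $\cX_C^{an}$, and finite \'etale covers satisfy $v$-descent \cite[\S9]{Sch}.

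\head{Crystals killed by $t$.} Let $\alpha,\beta$ be the maps to $B_{ij}$ from the charts $i$ and $j$. For local coordinates $u_\nu$, put
\[
z_\nu=\big(\beta(u_\nu)-\alpha(u_\nu)\big)/(t-p)\in B_{ij}.
\]
We use \cite[Prop.~5.12, Cor.~6.6]{BL}; see also \cite{Ti}. The ring $B_{ii}/(p,t)$ is the divided power algebra over $R_i$ on the $z_\nu$. Its spectrum is the divided power hull $T^\sharp$ of the zero section of the tangent bundle. The spectrum of $B_{ij}/(p,t)$ is a $T^\sharp$-torsor over the intersection of the two charts. So a crystal killed by $t$ has a nilpotent Higgs field $\theta$ on each chart, determined by
\begin{equation}\label{HT}
\varepsilon_{ii}=\textstyle\sum_I\theta^Iz^{[I]} .
\end{equation}

The functions $z_\nu$ are additive under composition. Hence, if $\theta$ has level $<p$, then $\exp(-\sum\theta_\nu z_\nu)\,\varepsilon_{ij}$ is $T^\sharp$-invariant, and it descends to a gluing of Higgs sheaves. It follows that these crystals are equivalent to Higgs sheaves $E$ of level $<p$ on $X\otimes\oo/t$. The crystal $\EE(E)$ attached to $E$ has $\varepsilon_{ij}=\exp(\sum\theta_\nu z_\nu)$.

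Any crystal $G$ killed by a power of $\pi$ is a successive extension of coherent sheaves on $X$ with zero Higgs field. This defines $[G]\in K_0(X)$. Since $\varphi(\pi)=\pi^p$, we have
\begin{equation}\label{degphi}
[\varphi^*G]=p\,\Fr^*[G],\qquad \deg\varphi^*G=p^2\deg G .
\end{equation}

The next lemma is the known relation between the prismatic Frobenius and the inverse Cartier transform. We include the computation, because we need it modulo $t^p$.

\begin{lm}\label{frob}
Let $E$ be a Higgs bundle of level $<p$ on $X\otimes\oo/t$, and let $(H,\nabla)=c(E)$, a connection over $\oo/t^p$. The Frobenius pull-back of $\EE(E)$ is the crystal with modules $H$ and with
\[
\varepsilon_{ij}=\textstyle\sum_{|I|<p}(t\nabla)^I\,z^I/I! .
\]
In particular, a $t\nabla$-lattice $M$ between $t^wH$ and $t^{-w}H$ defines a lattice of crystals whose reduction modulo $t$ is $\EE(M/tM)$.
\end{lm}

\begin{proof}
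We compute in $B_{ij}/t^p$. This ring has no $p$-torsion, and $t-p$ has divided powers in it. Apply $\varphi$ to the definition of $z_\nu$, and use Taylor's formula:
\[
-\varphi(z_\nu)=\alpha\Big(\frac{\sigma_ju_\nu-\sigma_iu_\nu}{p}\Big)+\sum_{|I|\ge1}\alpha\Big(\frac{\partial^I\sigma_ju_\nu}{p}\Big)\frac{(t-p)^{|I|}z^I}{I!}.
\]
The first term reduces to $h_{ij}(\Fr^*du_\nu)$. The second is the Taylor expansion of a primitive of the closed form $d\sigma_ju_\nu/p$, which reduces to $\zeta_j(\Fr^*du_\nu)$.

The pull-back of $\varepsilon_{ij}$ is $\exp(\sum\Fr^*\theta_\nu\,\varphi(z_\nu))$. The $\Fr^*\theta_\nu$ commute and are horizontal. So this exponential is the transition map in \eqref{cformula}, composed with the Taylor isomorphism $\sum_I\nabla_j^I\,(t-p)^{|I|}z^I/I!$. Modulo $(p,t^p)$, the terms with $|I|\ge p$ vanish, and we obtain the stated formula. The last assertion can be read off from it.
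\end{proof}

\subsection{The lattice generated by a framing}

Fix a representation $V$ of $\Pi$ over $\Fq$, with Laurent crystal $\cV$.

\begin{lm}\label{exist}
The Laurent crystal $\cV$ has lattices, and their reductions have vanishing Chern classes. If $\dim V=r$, then there is a lattice $\cE$ such that $\ov\cE$ is semistable. For any such $\cE$, the Higgs field of $\cE/t$ has level $<p$.
\end{lm}

\begin{proof}
Put $A^0=\prod A_i$ and $A^1=\prod A_{ij}$, and view the $\varepsilon_{ij}$ as a coaction $\rho:\cV\to\cV\otimes_{A^0}A^1$. Choose a finite $A^0$-submodule $P$ that spans $\cV$, and set $L_0=\rho^{-1}(P\otimes A^1)$. Then $L_0\subseteq P$ by the counit axiom, and $L_0$ contains $\pi^bP$ for large $b$. It is a subcomodule by coassociativity and flatness. So $L_0$ is a lattice.

If $L'\subseteq L$ are lattices, then the kernel and the cokernel of $\pi$ on $L/L'$ have the same class. So $[\ov L]$ does not depend on $L$. Since $\varphi^{n*}L$ is also a lattice, $[\ov L]=\Fr^{n*}[\ov L]$. Thus $\mathrm{ch}_i(\ov L)=q^i\,\mathrm{ch}_i(\ov L)$, and the Chern classes vanish.

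For a lattice $L$, define the integer $f(L)=\deg(L_0/\pi^bL)$, for $b\gg0$. It does not depend on $b$.

\head{CLAIM:} \emph{The function $f$ is bounded below.}
Let $\delta(L)$ be the least $\delta$ such that $\pi^\delta L_0\subseteq\pi^bL\subseteq L_0$ for some $b$. Then $L_0/\pi^bL$ is a successive extension of $\delta(L)$ quotients of $\ov L_0$. So $f(L)\ge-\gamma\,\delta(L)$, for a constant $\gamma$. By \eqref{degphi},
\[
f(\varphi^{n*}L)=q^2f(L)+f(\varphi^{n*}L_0),\qquad \delta(\varphi^{n*}L)\le q\,\delta(L)+\delta(\varphi^{n*}L_0).
\]
Put $\kappa=f(\varphi^{n*}L_0)/(q^2-1)$. Iterating, we find that $q^{2j}(f(L)+\kappa)\ge-\gamma'q^j$ for all $j$, with $\gamma'$ independent of $j$. Hence $f(L)\ge-\kappa$, and the CLAIM is proved.

\smallskip
Let $\cE$ minimize $f$. Passing to the reflexive hull does not increase $f$, so we may assume that $\ov\cE$ is torsion free. Its Higgs field is nilpotent and its rank is $r$, so it is a Higgs sheaf of level $<p$. If it had a quotient of negative degree, then the kernel of the map from $\cE$ to that quotient would have smaller $f$. So $\ov\cE$ is semistable, and $\cE$ is locally free.

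It remains to bound the level of $\cE/t$. Shrink a chart so that $\cE$ and $\varphi^{n*}\cE$ have bases that differ by a diagonal matrix of powers of $\pi$. The two matrices of $\varepsilon_{ii}$ are conjugate. The one for $\varphi^{n*}\cE$ is the identity modulo $t$, because $(z^{[I]})^p=0$ modulo $(p,t)$ for $I\ne0$. Comparing traces in \eqref{HT}, we get $\operatorname{tr}\theta^I=0$ on $\cE/t$ for all $I\ne0$. As $r<p$, Newton's identities and the Cayley--Hamilton theorem give $(\sum\xi_\nu\theta_\nu)^r=0$, for indeterminates $\xi_\nu$. So all products of $r$ components of $\theta$ vanish.
\end{proof}

\begin{lm}\label{bounded}
Let $V$ have any dimension, and let $\cE$ be a lattice such that $\ov\cE$ is good. Suppose that $v\in(V\cap\cE(x))^m$ generates $V$ as a representation. Then the good quotients of $\cE$ that kill $v$ are all quotients of a single one.
\end{lm}

\begin{proof}
By Lemma \ref{goodlemma}(3), $\cE/\pi^j$ has a largest good quotient $Q_j$ that kills $v$, and $Q_{j+1}/\pi^j=Q_j$. So $Q=\varprojlim Q_j$ is a quotient crystal of $\cE$ that kills $v$. We must show that $\cQ=Q[1/t]$ is zero.

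Let $Q^{tf}$ be $Q$ modulo its $\pi$-power torsion. For large $j$, its reduction is the kernel of $Q_{j+1}\to Q_j$, which is good. So $Q^{tf}$ and $\cQ$ are locally free.

Now $\cQ'=\varphi^{n*}\cQ$ is another quotient of $\cV\simeq\varphi^{n*}\cV$. It kills $v$, because $v$ is Frobenius invariant. Let $Q'$ be the image of $\cE$ in $\cQ'$. Then $[\ov{Q'}]=\Fr^{n*}[\ov{Q^{tf}}]$, so $\ov{Q'}$ is good by Lemma \ref{goodlemma}(2). Hence $Q'$ is locally free, and each $Q'/\pi^j$ is a good quotient that kills $v$. Therefore $\cQ'$ is a quotient of $\cQ$. The ranks agree, so $\cQ'=\cQ$. By Fact \ref{etale}, $\cQ$ comes from a quotient of $V$ that kills $v$. This quotient is zero.
\end{proof}

\subsection{The fixed points of $\Phi^n$}

A \emph{framed representation} is a representation $V$ of $\Pi$ of dimension $r$ over $\Fq$, together with a tuple $v\in V^m$ that generates it.

\begin{tm}[{\bf Periodic points are representations}]\label{fix}
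The fixed points of $\Phi^n$ on $F(O/t)$ are in bijection with the isomorphism classes of framed representations $(V,v)$. A fixed point lifts to $F'(O/t)$ if and only if $V$ is not absolutely irreducible.
\end{tm}

\begin{proof}
For $b\in\{1,2,\dots,\infty\}$, let $\mathcal F_b$ be the set of isomorphism classes of pairs $(\cE,v)$ of the following kind: $\cE$ is a locally free crystal over $\oo/t^b$, $v\in\cE(x)^m$, and the reduction of the pair modulo $t$ belongs to $F(\oo/t)$. Thus $\mathcal F_1=F(\oo/t)$. These pairs have no automorphisms, so $\mathcal F_\infty=\varprojlim\mathcal F_b$.

The crystal $\varphi^*\cE$ is defined modulo $t^{pb}$. By Lemma \ref{frob}, the lattice $M$ of \S\ref{Phi} defines a lattice between $t^w\varphi^*\cE$ and $t^{-w}\varphi^*\cE$. This is a locally free crystal modulo $t^{pb-2w}$. As $pb-2w\ge2b$, we obtain maps $\Phi:\mathcal F_b\to\mathcal F_{2b}$. They commute with reduction, and they lift the self-map $\Phi$ of $\mathcal F_1$.

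If $y\in\mathcal F_1$ is fixed by $\Phi^n$, then the points $\Phi^{nj}(y)\in\mathcal F_{2^{nj}}$ are compatible. Their limit is the only fixed point of $\Phi^n$ in $\mathcal F_\infty$ above $y$. So we may work with $\mathcal F_\infty$, in the colimit over $\oo$.

\head{From fixed points to representations.} A fixed point $(\cE,v)$ gives an isomorphism $\varphi^{n*}\cE[1/t]\simeq\cE[1/t]$ that fixes $v$. By Fact \ref{etale} we get a representation $V$, with $v\in V^m$. Suppose that a non zero quotient of $V$ kills $v$. The image of $\cE$ in its Laurent crystal has good reduction, by Lemmas \ref{exist} and \ref{goodlemma}(2), and this reduction kills $v$. This is impossible, so $v$ generates $V$.

\head{From representations to fixed points.} Let $(V,v)$ be framed. Take a semistable lattice as in Lemma \ref{exist}, and rescale it so that its fiber contains $v$. Let $\cE$ be the kernel of the map to the largest good quotient that kills $v$ (Lemma \ref{bounded}). This is a semistable lattice, and $v$ generates $\ov\cE$. It is the only such lattice, by the proof of CLAIM 3 in Proposition \ref{langton}. By Lemma \ref{exist}, $(\cE,v)\in\mathcal F_\infty$. By uniqueness, it is fixed by $\Phi^n$. The two constructions are mutually inverse.

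\head{Reducibility.} Suppose that $V\otimes\mathbb F_{q^j}$ has a proper non zero quotient. As above, the image of $\cE$ in the corresponding Laurent crystal is locally free with good reduction. Modulo $t$, it gives a point of $F'(O/t)$.

Conversely, suppose that the fixed point lifts to $F'(\oo/t)$. The proof of Lemma \ref{red} applies to each map $\mathcal F_b\to\mathcal F_{2b}$. So, for arbitrarily large $b$, the crystal $\cE/t^b$ has a good quotient $Q$ that is locally free over $\oo/t^b$, of rank strictly between $0$ and $r$. Choose a primitive vector $e\in\cE(x)$ killed by $Q$. Evaluation at $e$ gives a surjection
\[
\cE\otimes_\oo\cE(x)^\vee\longrightarrow\cE\longrightarrow Q
\]
which kills the identity of $\cE(x)$. The source is a lattice for the representation $\operatorname{End}(V)\simeq V^{\oplus r}$, on which $\Pi$ acts by left multiplication. If $V$ were absolutely irreducible, then the identity would generate this representation, by Burnside's theorem. Lemma \ref{bounded} would then bound $b$.
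\end{proof}

\section{The trace formula}\label{trace}

\head{Assumptions in \S\ref{trace}.} We fix an immersion of $F_{Hod}$ in a projective space $\PP$ over $k$, of dimension $e$. Analytic spaces are Berkovich spaces over $K$, and closed subsets are regarded as germs. From \cite{Be93} we use base change for $Rf_!$, Poincar\'e duality for smooth morphisms, continuity, and the comparison with algebraic cohomology. In \S\S\ref{tubes} and \ref{lefschetz}, the coefficients are $\Lambda=\mathbb Z/\ell^j$.

The scheme $F$ may be very singular, and its points modulo $t$ need not lift to $O$. For this reason we let $\Phi$ act on a tubular neighborhood of $F$ in $\PP$, which is smooth.

\subsection{The cohomology of tubes}\label{tubes}

Let $Y\to\PP$ be a morphism from a projective $k$-scheme, with image $Z$. We have in mind $Y=F$ and $Y=F'$. Embed $Y$ in $\PP'\times\PP$, for some projective space $\PP'$. For a rational number $b>0$, consider the locus where the equations of $Y$, evaluated on normalized coordinates, have absolute value at most $|t|^b$. Let $U_b\subseteq\PP^{an}$ be its projection. Thus
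\[
U_b(K)=\{y\in\PP(O)\ :\ y\bmod t^b\text{ lifts to }Y(O/t^b)\}.
\]
The projection is smooth, so $U_b$ is a compact analytic domain \cite[\S5]{BoL}. Its cohomology is finite \cite[\S5]{Be94}. The projection is also open, so $U_{b'}$ lies in the interior of $U_b$ for $b'>b$. The intersection of the $U_b$ is $Z^{an}$. Their union is the set of points that specialize into $Z$. Put $U_{>b}=\bigcup_{b'>b}U_{b'}$, an open subset of $\PP^{an}$.

\begin{lm}\label{tube}
The restriction $H^*(U_{>b})\to H^*(Z^{an})=H^*(Z)$ is an isomorphism.
\end{lm}

\begin{proof}
For every rational $\mu>1$, the field $K$ is also the completed algebraic closure of $k(\!(t^\mu)\!)$. So it has a continuous $k$-automorphism that multiplies the valuation by $\mu$. Since $Y$ is defined over $k$, this automorphism gives isomorphisms $H^*(U_{\mu b})\simeq H^*(U_b)$ that commute with restrictions. In particular, the length $l$ of $H^*(U_b)$ does not depend on $b$.

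The system $H^*(U_b)\to H^*(U_{\mu b})\to H^*(U_{\mu^2b})\to\cdots$ is thereby identified with the iteration of one endomorphism of a module of length $l$. Its colimit is $H^*(Z)$, by continuity. By Fitting's lemma, $H^*(U_b)\to H^*(Z)$ is surjective, and its kernel dies in $H^*(U_{\mu^lb})$. Since $\mu$ can be taken close to $1$, this kernel dies in $H^*(U_{b'})$ for every $b'>b$. Hence $H^*(U_{>b})=\varprojlim_{b'>b}H^*(U_{b'})=H^*(Z)$.
\end{proof}

\subsection{A Lefschetz formula for maps defined modulo $t$}\label{lefschetz}

Call a set \emph{compact semialgebraic} if it is a finite union of images, under algebraic maps, of subsets of closed unit polydiscs cut out by finitely many polynomial inequalities $|g|\le|t|^b$.

Let $\Gamma\subseteq U_a\times U_1$ be compact semialgebraic. Assume that for every $y\in U_a(K)$ the fiber $\Gamma_y(K)$ is a single congruence class $\Phi(y)$ modulo $t$, and that $\Phi(y)$ depends only on $y$ modulo $t^a$. The theory of algebraically closed valued fields is model complete \cite{Ro}. So these properties persist over all complete algebraically closed extensions of $K$.

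Put $U=U_{>a}$, and restrict $\Gamma$ to $U$. The first projection $p_1:\Gamma\to U$ is topologically proper, and its geometric fibers are closed polydiscs. So $Rp_{1*}\Lambda=\Lambda$, also after any base change. We define
\[
\Phi^*=(p_1^*)^{-1}p_2^*,
\]
an endomorphism of the perfect complex $R\Gamma(U)\simeq R\Gamma(Z)$. It is compatible with change of $\Lambda$.

\begin{pr}[{\bf Lefschetz formula}]\label{lef}
If $\Phi^n$ fixes only finitely many classes modulo $t$, then their number is $\Tr((\Phi^*)^n\,|\,H^*(Z))$.
\end{pr}

\begin{proof}
The $n$-fold composite of $\Gamma$ satisfies the same assumptions. It is the image of $\Gamma\times_U\dots\times_U\Gamma$, so it induces $(\Phi^*)^n$. We may therefore assume that $n=1$, and it is enough to prove the formula in $\Lambda$.

\head{The class of the graph.} Let $\delta$ be the cycle class of the diagonal of $U\times U$. Its pull-back by $p_2\times1:\Gamma\times U\to U\times U$ is supported on $(p_1\times1)^{-1}(\Gamma)$. The map $p_1\times1$ induces an isomorphism in cohomology over every open subset of $U\times U$. So there is a unique class $\gamma\in H^{2e}_\Gamma(U\times U)$ such that
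\begin{equation}\label{gamma}
(p_1\times1)^*\gamma=(p_2\times1)^*\delta
\end{equation}
in cohomology with supports in $(p_1\times1)^{-1}(\Gamma)$.

\head{The global term.} By base change, $R\mathrm{pr}_{1!}\Lambda$ is the constant complex $R\Gamma_c(U)$. By symmetry and duality, $R\mathrm{pr}_{2*}\Lambda$ is the constant complex $R\Gamma(U)$. Since $\Gamma\subseteq U\times U_1$ and $U_1$ is compact, $\gamma$ defines an element of
\[
H^{2e}_c(U,R\mathrm{pr}_{2*}\Lambda)=H^{2e}\big(R\Gamma(U)\otimes R\Gamma_c(U)\big)=\operatorname{End}R\Gamma(U).
\]
This endomorphism is $\eta\mapsto\mathrm{pr}_{1!}(\gamma\cup\mathrm{pr}_2^*\eta)$. The same formula with $\delta$ in place of $\gamma$ gives the identity. So, by \eqref{gamma} and base change, the endomorphism is $\Phi^*$. Restriction to the diagonal $\Delta$, followed by integration, is the Poincar\'e pairing. Therefore the trace of $\Phi^*$ is $\int_U\Delta^*\gamma$.

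\head{The local terms.} The class $\Delta^*\gamma$ is supported on $\Delta^{-1}(\Gamma)$. By model completeness, this set is the union of the finitely many fixed closed balls of radius $|t|$. Let $B$ be one of them, with center $y\in U_1(K)$. Let $B'\subseteq U$ be the open ball of radius $|t|^a$ around $y$. Over $B'$ we have $\Gamma=B'\times B$, so $p_1$ has the section $y'\mapsto(y',y)$. Pull \eqref{gamma} back along this section. We find that $\gamma$ is, over $B'$, the class of $B'\times\{y\}$. Hence $\Delta^*\gamma$ is the class of the point $y$ near $B$, and $B$ contributes $1$.
\end{proof}

\subsection{Counting framed representations}

\begin{tm}[{\bf Framed trace formula}]\label{ftf}
The number of framed representations $(V,v)$ is $\Tr(\Psi^n\,|\,H^*(F))$. The number of those for which $V$ is not absolutely irreducible is $\Tr(\Psi^n\,|\,H^*(F^{ns}))$.
\end{tm}

\begin{proof}
Let $(Y,Z,Z_{Hod})$ be either $(F,F,F_{Hod})$ or $(F',F^{ns},F^{ns}_{Hod})$. By \eqref{Phimap} and Lemma \ref{red}, $\Phi$ sends each point of $U_a(K)$ to a class modulo $t$ in $U_1(K)$. This class depends only on the point modulo $t^a$. In view of Theorem \ref{fix} and Proposition \ref{lef}, it is enough to prove two claims.

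\head{CLAIM 1:} \emph{The graph of $\Phi$ is the set of $K$-points of a compact semialgebraic set $\Gamma$.}
Let $y=(E,v)$. The reduction of $y$ modulo $t^{4r}$ is a point of the scheme-theoretic preimage of $F$ under the Frobenius of $\PP$. The connection $H=c(E)$ is the pull-back of a family on that scheme. We assert that $y'$ belongs to the class $\Phi(y)$ if and only if the following data exist over $O/t^{2w+1}$:
\begin{itemize}
\item a point $(M,v')$ of $F_{Hod}$ with $\lambda=t$, congruent to $y'$ modulo $t$;
\item morphisms of $t$-connections $f:M\to(H,t\nabla)$ and $g:(H,t\nabla)\to M$, with $fg=gf=t^{2w}$ and $f(v')=t^w\Fr^*v$.
\end{itemize}
The lattice of Proposition \ref{langton} provides such data, because $4w+1\le4r$. Conversely, given the data, $f(M)$ contains $t^{2w}H$ and the kernel of $f$ lies in $tM$. So $t^{-w}f(M)$ is a lattice with reduction $(M,v')$ modulo $t$. It has the properties listed in Proposition \ref{langton}, and we conclude by uniqueness.

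The data are points of schemes of finite type over $k[t]$ with values in quotients of $O$, subject to congruences. On affine charts, such points are described by inequalities $|g|\le|t|^b$ in unit polydiscs. CLAIM 1 follows.

\head{CLAIM 2:} \emph{We have $\Phi^*=\Psi$ on $H^*(Z)$.}
Let $Z^\flat\subseteq Z_{Hod}$ be the preimage of $\{0\}\times\Aa^1$ under the Hodge--Hitchin morphism. It is proper over $\Aa^1$, with fiber $Z$ at $0$. The $p$-curvature of $c(E)$ is nilpotent. So $\psi(y)=t\cdot c(y)$ defines a morphism from $Z_K$ to the fiber of $Z^\flat_K$ at $\lambda=t$.

Let $y\in Z(\oo)$. By properness, $\psi(y)$ extends to an $\oo$-point of $Z^\flat$. This point is a semistable $t\nabla$-lattice in $c(E)[1/t]$ generated by $\Fr^*v$. By CLAIM 3 in Proposition \ref{langton}, it is the lattice that defines $\Phi(y)$. So $(y,\psi(y))\in\Gamma$. As $\oo$ varies, these points $y$ are dense in $Z^{an}$. Hence the graph of $\psi^{an}$ lies in $\Gamma$, and
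\begin{equation}\label{restr}
(\Phi^*\eta)|_Z=\psi^*\eta\qquad\text{for }\eta\in H^*(U).
\end{equation}

Let $\DD$ be the closed disc $|\lambda|\le|t|$, and let $Z^\flat_\DD$ be the part of $(Z^\flat_K)^{an}$ above it. This space is compact, and its points specialize into $Z$. So it lies in $U_{>\epsilon}$, for some $0<\epsilon<a$. The family $Z^\flat\to\Aa^1$ is constant over $\Gm$, and $\DD$ is acyclic. By proper base change, $H^*(Z^\flat_\DD)\to H^*(Z)$ is an isomorphism.

A class $\eta_0\in H^*(Z)$ extends to a class $\eta\in H^*(U_{>\epsilon})$, by Lemma \ref{tube}. It also extends to a class $\eta'\in H^*(Z_{Hod})$. The two extensions agree on $Z$, hence on $Z^\flat_\DD$. Since $\Gm$ is connected, \eqref{restr} gives
\[
\Phi^*\eta_0=\psi^*\eta=\psi^*\eta'=c^*\eta'=\Psi\eta_0.\qedhere
\]
\end{proof}

\subsection{Counting irreducible and semisimple representations}

\begin{tm}[{\bf Irreducible representations and stable Higgs bundles}]\label{irr}
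Let $4r<p$ and $q=p^n$. The number $I_r(q)$ of isomorphism classes of absolutely irreducible representations $\Pi\to GL_r(\Fq)$ is $\Tr(\Psi^n\,|\,H^*_c(N^s))$.
\end{tm}

\begin{proof}
Take $m=1$. An absolutely irreducible representation has $1+q+\dots+q^{r-1}$ framings, up to isomorphism. By Theorem \ref{ftf},
\[
(1+q+\dots+q^{r-1})\,I_r(q)=\Tr\big(\Psi^n\,|\,H^*_c(F\setminus F^{ns})\big).
\]
The morphism $F\setminus F^{ns}\to N^s$ is proper, and its geometric fibers are projective spaces of dimension $r-1$. The class $\xi=c_1(E(x))\in H^2(F_{Hod},\mathbb Q_\ell)$ restricts to $r$ times the hyperplane class on each of them. By the Leray--Hirsch theorem,
\[
H^*_c(F\setminus F^{ns})=\textstyle\bigoplus_{i=0}^{r-1}\xi^i\,H^*_c(N^s).
\]
Finally, $\Psi\xi=p\xi$, by property (1) in \S\ref{cartier}. So the right side of the first identity has the same factor $1+q+\dots+q^{r-1}$, which we cancel.
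\end{proof}

\begin{tm}[{\bf Betti--Dolbeault trace formula}]\label{main}
Let $4r<p$ and $q=p^n$. The number $S_r(q)$ of isomorphism classes of semisimple representations $\Pi\to GL_r(\Fq)$ is
\[
S_r(q)=\Tr\big(\Psi^n\,|\,H^*(M_{Dol})\big)=\Tr\big(\Psi^n\,|\,H^*(M_{dR})\big).
\]
\end{tm}

\begin{proof}
We indicate the rank by a subscript. A semisimple representation over $\Fq$ is the same as a multiset of irreducible representations over $\ov{\mathbb F}_p$ that is invariant under the $q$-th power Frobenius. Hence $S_r(q)$ is the coefficient of $T^r$ in
\begin{equation}\label{exp}
\exp\Big(\sum_{i\le r}\sum_{j\ge1}I_i(q^j)\,T^{ij}/j\Big).
\end{equation}

Let $M^{(j)}\subseteq M_{Hod}$ be the closed subset of objects with at least $j$ Jordan--H\"older factors, and let $N^{(j)}=N\cap M^{(j)}$. These subsets are $\Gm$-stable, and $c(N^{(j)})\subseteq M^{(j)}$. Direct sum induces a proper morphism
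\[
\Big(\coprod_{r_1+\dots+r_j=r}N^s_{r_1}\times\dots\times N^s_{r_j}\Big)\Big/\Sigma_j\longrightarrow N^{(j)}\setminus N^{(j+1)},
\]
where $\Sigma_j$ is the symmetric group. It is bijective on geometric points, so it is a universal homeomorphism. Direct sum is defined for $\lambda$-connections, and it commutes with $c$. So the induced isomorphism on $H^*_c$ commutes with $\Psi$.

Thus $\bigoplus_jH^*_c(N^{(j)}\setminus N^{(j+1)})$ is the part of total rank $r$ of the graded symmetric algebra on $\bigoplus_iH^*_c(N_i^s)$. It follows that $\Tr(\Psi^n\,|\,H^*(N))$ is the coefficient of $T^r$ in
\[
\exp\Big(\sum_{i\le r}\sum_{j\ge1}\Tr\big(\Psi^{nj}\,|\,H^*_c(N^s_i)\big)\,T^{ij}/j\Big).
\]
By Theorem \ref{irr}, this series is \eqref{exp}. This proves the first equality. The second follows from the cyclic invariance of the trace.
\end{proof}

\begin{rmk}[{\bf Rank one}]
For $r=1$ we have $N=\operatorname{Pic}^\tau(X)$, and $\Psi$ is the pull-back by $L\mapsto L^{\otimes p}$. Its $n$-th power has Lefschetz number $\#\operatorname{Pic}(X)[q-1]$. In this case Theorem \ref{main} amounts to Kummer theory, together with the specialization theorem for covers of degree prime to $p$.
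\end{rmk}

\subsection{Fundamental groups of two distinct lifts}

\begin{tm}[{\bf Same variety, different lifts}]\label{indep}
Let $\cX_1,\cX_2$ be smooth and projective over $W$, with isomorphic connected special fibers. Let $\Pi_1,\Pi_2$ be the fundamental groups of their geometric generic fibers. Let $4r<p$, and let $q$ be a power of $p$. Then $\Pi_1$ and $\Pi_2$ have the same number of semisimple representations of dimension $r$ over $\Fq$, and the same number of absolutely irreducible ones. Moreover,
\[
\#\operatorname{Hom}\big(\Pi_1,GL_r(\Fq)\big)=\#\operatorname{Hom}\big(\Pi_2,GL_r(\Fq)\big).
\]
In particular, their character varieties of rank $r$ over $\mathbb F_p$ have the same zeta function and the same dimension.
\end{tm}

\begin{proof}
Choose base points with the same reduction. The schemes $N$ and $F$ depend only on the pointed special fiber. So does $\Psi$, by Lemma \ref{intrinsic}. By Theorem \ref{main}, the numbers $S_i(q)$ agree for all $i\le r$ and all $q$. They determine the $I_i(q)$ by \eqref{exp}. They also determine the zeta function of the character variety, and hence its dimension.

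By Theorem \ref{ftf}, the number $P_m$ of representations framed by $m$ vectors is the same for the two groups. The group $\operatorname{Aut}V$ acts freely on the generating $m$-tuples of $V$. The proportion of $m$-tuples that generate tends to $1$ as $m$ grows. Therefore, for $i=1,2$,
\[
\lim_{m\to\infty}q^{-rm}P_m=\sum_{V}\frac1{\#\operatorname{Aut}V}=\frac{\#\operatorname{Hom}(\Pi_i,GL_r(\Fq))}{\#GL_r(\Fq)},
\]
where $V$ runs over the isomorphism classes of $r$-dimensional representations of $\Pi_i$ over $\Fq$.
\end{proof}

\end{document}
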